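\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}

\DeclareMathOperator{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ov}{\mathrm{ov}}
\newcommand{\KL}[2]{D(#1\,\|\,#2)}
\def\eps{\epsilon}

\begin{document}

\title{Lower Bounds for Distributed and Streaming Planted Clique}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
  We study how much communication is needed to detect a clique of size
  $k$ planted in a random graph on $n$ vertices.  In the broadcast
  congested clique, each vertex of a random directed graph knows its
  outgoing edges and broadcasts one bit per round.  Counting edges
  solves the problem in $O(\log n)$ rounds once $k \gg \sqrt n$.  Chen
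  and Grossman proved that polynomially many rounds are needed for
  $k \le n^{1/4-\eps}$, and asked whether this remains true up to
  $n^{1/2-\eps}$.  For every $k \le n^{1/2-\eps}$ we prove the following.
  \begin{itemize}
  \item The broadcast congested clique needs $n^{1-o(1)}/k^2$ rounds.
    This answers their question.
  \item If the graph is undirected and each edge is given to its larger
    endpoint, then $n^{1-o(1)}/k$ rounds are needed.  This is tight up
    to the $n^{o(1)}$ factor.
  \item If $k$ players each hold a block of $n/k$ such vertices, with
    one clique vertex per block, then $\Omega(n^2/k^2)$ bits are needed
    in total.  This is tight up to $O(\log^2 n)$.  It follows that
    $p$-pass streaming algorithms need $\Omega(n^2/(pk^3))$ bits of
    memory, where the earlier bound was of order $n^2/(pk^4)$.
  \end{itemize}
\end{abstract}

\section{Introduction}

In the \emph{planted clique} problem, a graph on $n$ vertices is drawn
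from one of two distributions.  Under $P_0$, each edge is present
independently with probability $1/2$.  Under $P_1$, we also choose a
uniformly random set $C$ of $k$ vertices and add all edges inside $C$.
An algorithm tries to make its \emph{advantage}
\[
  |P_1(\text{accept}) - P_0(\text{accept})|
\]
at least $1/3$.  Exhaustive search does this for $k \ge 3\log n$, but no
polynomial time algorithm is known for $k = o(\sqrt n)$.  The conjecture
that none exists underlies many hardness results in
statistics~\cite{BR13,BB20}.  Unconditional lower bounds that reach
$n^{1/2-\eps}$ are known for particular families of algorithms, such as
statistical queries~\cite{FGRVX17} and sums of squares~\cite{BHKKMP19}.

One can instead allow unlimited computation and restrict communication.
Chen and Grossman~\cite{CG19} did this in the \emph{broadcast congested
clique}.  The graph is directed, player $i$ sees row $i$ of the
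adjacency matrix, and in each round every player writes one bit on a
common blackboard.  That bit may be any function of the row and of all
that has been written before.  They showed that $n^{\Omega(1)}$ rounds
are necessary for $k \le n^{1/4-\eps}$, and that
$(n/k)\,\mathrm{polylog}(n)$ rounds are enough.

They left open whether the lower bound extends to $k = n^{1/2-\eps}$.
The difficulty is adaptivity.  Each message says a little about where
the clique might be, and later messages can be aimed accordingly.  A
similar gap appears for streaming algorithms.  Storing a random induced
subgraph solves the problem with $O((n/k)^2\log^2 n)$ bits, while the
known lower bound is of order $n^2/k^4$~\cite{RWYZ21}, which becomes
trivial as $k$ approaches $\sqrt n$.

\paragraph{Our results.}
We answer the question of Chen and Grossman.  In their model, any
protocol with constant advantage needs $n/(k^2\, 2^{O(\sqrt{\log n})})$
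rounds (Theorem~\ref{thm:directed}).  Thus the number of rounds drops
from polynomial to logarithmic at $k = n^{1/2 \pm o(1)}$, the same place
where the running time is conjectured to drop.

For undirected graphs in which each edge is given to its larger
endpoint, we find the right exponent for the number of rounds.  It is
$n^{1\pm o(1)}/k$ for all
$\log n \ll k \le \sqrt n/2^{O(\sqrt{\log n})}$
(Theorem~\ref{thm:rounds}).  In particular, nearly $\sqrt n$ rounds are
still needed just below the threshold.

We then merge the vertices into $k$ blocks, with one clique vertex in
each, and give each block to one player.  For
$k \le c_0\sqrt{n/\log n}$, where $c_0>0$ is a constant, the players
need $\Omega(n^2/k^2)$ bits in total (Theorem~\ref{thm:total}).  This is
optimal up to $O(\log^2 n)$.  For the standard distribution $P_1$, it
implies that $p$-pass streaming algorithms need $\Omega(n^2/(pk^3))$
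bits of memory, even with vertex arrivals.  It also implies that
$\Omega(n^2/(k^3\log n))$ adaptive linear measurements with polynomially
bounded integer coefficients are needed (Corollary~\ref{cor:stream}).

Some gaps remain.  The number of rounds for directed graphs lies between
roughly $n/k^2$ and $n/k$, and the memory for one pass lies between
roughly $n^2/k^3$ and $n^2/k^2$.  Our proofs need the players' inputs to
be independent given the clique, so they do not cover undirected graphs
in which both endpoints see each edge.

\paragraph{Related work.}
The closest work is~\cite{CG19}.  The lower bound of Feldman et
al.~\cite{FGRVX17} for the bipartite problem reaches $n^{1/2-\eps}$ and
covers algorithms that take a single adaptively chosen bit from each row.
Here a row may be consulted polynomially many times.  Rashtchian,
Woodruff, Ye and Zhu~\cite{RWYZ21} reduce from multiparty set
disjointness, with the edges scattered among the players.  As far as we
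know, the resulting bounds of order $n^2/k^4$ were the best known for
detection by streaming algorithms or by general linear measurements.
Garg, Hastings, Pabbaraju and Sharan~\cite{GHPS26} prove multi-pass
bounds for planted bicliques with vertex arrivals, which are nearly
tight when the memory is logarithmic.

Our treatment of adaptivity comes from the lower bound of Price and
Woodruff~\cite{PW13} for adaptive sparse recovery.  They observe that an
algorithm that has learned little has a spread out posterior, and that
no measurement can learn much against such a posterior.  Alternating the
two statements controls the whole run.

We use several other known ideas.  Stopping a computation when a
likelihood ratio becomes large is standard in memory lower bounds for
learning~\cite{Raz17,GRT18}.  The factorization of transcript
probabilities is the cut-and-paste property of~\cite{BJKS04}.  The
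inductions over coordinates follow the usual proofs of
hypercontractivity~\cite{Bon70} and strong data processing~\cite{AG76}.
Section~\ref{sec:total} combines strong data processing with an
inequality of Jayram~\cite{Jay09}, as was done for distributed
estimation in~\cite{BGMNW16}.

\paragraph{Our techniques.}
In~\cite{PW13}, progress is measured by mutual information.  This is too
coarse for planted clique.  The degrees alone carry about $k^3/n$ bits
about $C$ and are harmless.  Yet the names of $2\log n$ clique vertices
take only $O(\log^2 n)$ bits and give away the whole clique.  We
therefore run the same two-step argument with a different measure of
progress.

For each player, we track the likelihood ratio of its own messages when
its row is planted on $C$.  As long as these ratios are at most $K$, the
posterior on $C$ is spread out, in the sense that an overlap between
independent samples is favored by a factor of at most $K$ per shared
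vertex.  This holds however the players interact, and it makes the
transcript look null when $Kk^2 \ll n$.  Conversely, H\"older's
inequality shows that against such a posterior, a player who writes much
fewer than $n/k^2$ bits is very unlikely to push its ratio above $K$.
So with high probability no player is the first to do so.

When edges belong to their larger endpoints, the ratio of player $j$
depends only on the clique vertices below $j$.  We can then expose $C$
one vertex at a time and replace H\"older's inequality by a
hypercontractive inequality.  This raises the bound to nearly $n/k$.

For players who hold blocks, we make the posterior explicit.  We compare
the planted distribution with a decoy distribution in which each clique
row is planted on a fresh sample from the posterior.  The players first
announce a few statistics, resembling one sweep of belief propagation.
After that the decoy posterior is a flat product distribution which
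later messages barely move.  Against it, each bit reveals only
$O(k^2/n^2)$ about whether the planting is real.

\section{Notation}

Logarithms written $\log$ are binary.  The divergence $\KL{P}{Q}$ is in
nats, and $U$ is the uniform distribution on a cube.  Norms of functions
on a cube are taken under $U$.  We write
$h^2(P,Q) = \sum_\omega (\sqrt{P(\omega)}-\sqrt{Q(\omega)})^2$.  Total
variation distance is at most $h$, and $h^2 \le D \le \chi^2$.  The
relation $\lesssim$ hides an absolute constant.  We assume that
$k \ge 2$ and that $n$ is large, and we put
\[
  \rho = k/n, \qquad \lambda = k^2/n .
\]

Edges are encoded by $+1$ and non-edges by $-1$.  Vertex $i$ has a row
$x_i \in \{\pm1\}^{J_i}$.  In the \emph{directed model}
$J_i = [n]\setminus\{i\}$, and in the \emph{undirected model}
$J_i = \{1,\dots,i-1\}$.  For any $C \subseteq [n]$, a row $x$ of vertex
$i$ that is planted on $C$ has density
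\[
  L_C(x) = \prod_{j \in C \cap J_i} (1+x(j))
\]
with respect to $U$.  We write $P_C$ for the distribution in which the
rows of $C$ are planted on $C$, and $\E_0$ for expectation under $P_0$.

A \emph{protocol} is a finite binary tree.  Each internal node names a
player, who writes a bit determined by the node and by its input.  Since
we bound the advantage between two fixed distributions, random coins can
be fixed, and we only consider deterministic protocols.  We delete nodes
that no input reaches.  For a node $v$, let $A_i(v)$ be the set of inputs
of player $i$ consistent with the bits it wrote on the way to $v$, and
let $\alpha_i(v) = U(A_i(v))$.  Then $P_0(v) = \prod_i \alpha_i(v)$.

A \emph{tilt} for player $i$ is a nonnegative function on the nodes that
equals $1$ at the root, is a martingale under $P_0$, and changes only
when player $i$ writes.  For a fixed input $x$, the function
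$\one[x \in A_i(v)]/\alpha_i(v)$ is a tilt.  A \emph{stopping node} is
the node reached at a stopping time.

\begin{fact}\label{fact:tilt}
  Let $\tau$ be a stopping node.
  \begin{enumerate}
  \item[(a)] If the $\sigma_i$ are tilts for distinct players, then
    $\E_0 \prod_i \sigma_i(\tau) = 1$.
  \item[(b)] If player $i$ writes at most $r$ bits, then
    $\E_0\, \alpha_i(\tau)^{-\gamma} \le 2^{\gamma r}$ for
    $0 \le \gamma \le 1$.
  \end{enumerate}
\end{fact}
\begin{proof}
  At most one factor in (a) changes at each step, so the product is a
  martingale.  For (b), let $t(v)$ be the number of bits that player $i$
  has written.  Then $2^{-t(v)}/\alpha_i(v)$ is a supermartingale.  This
  gives the case $\gamma=1$, and Jensen's inequality gives the rest.
\end{proof}

\section{Lower bound for the broadcast congested clique}\label{sec:directed}

In this section and the next there is one player per vertex, and each
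writes at most $r$ bits, where $1 \le r \le n$.  Set
\[
  m = \lceil 3\sqrt{\log n}\,\rceil, \qquad K = 2^m,
  \qquad\text{so that}\qquad K^{1-m} \le n^{-6}.
\]

\subsection{Bounded likelihood ratios keep the posterior spread}

This subsection applies to both models.  For every player $i$ and every
set $C$, whether or not it contains $i$, define the tilt
\[
  g_i(v,C) = \E_{x \sim U}[\,L_C(x) \mid x \in A_i(v)\,].
\]
Then $P_C(v) = P_0(v)\prod_{i \in C} g_i(v,C)$.  Say that player $i$
\emph{overflows} at the first node where $g_i(v,C) > K$.

\begin{lemma}\label{lem:cap}
  There is a tilt $\hat g_i(\cdot,C)$ for player $i$ with values in
  $[0,K]$, depending on $C$ only through $C \cap J_i$, such that
  $\hat g_i \ge g_i$ as long as player $i$ has not overflowed.
\end{lemma}
\begin{proof}
  Let $\tilde g$ equal $g_i$ before the overflow and $0$ from the
  overflow on.  It is a supermartingale with values in $[0,K]$.  We
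  define $\hat g_i$ from the root down, keeping
  $\tilde g \le \hat g_i \le K$.  Suppose player $i$ writes at $v$.  On
  the children of $v$ put $\hat g_i = \tilde g + s(K - \tilde g)$.  The
  mean over the children is at most $\tilde g(v) \le \hat g_i(v)$ for
  $s=0$, and is $K$ for $s=1$.  So some $s \in [0,1]$ makes it equal to
  $\hat g_i(v)$.
\end{proof}

Write $w(v,C) = \prod_{j \in C}\hat g_j(v,C)$, and let $w_{-i}$ be the
same product without $j=i$.  These are unnormalized posterior weights.
The next lemma says that they are spread out.  For sets
$D_1,\dots,D_q$, let $\ov = \sum_l |D_l| - |\bigcup_l D_l|$.

\begin{lemma}\label{lem:spread}
  For any sets $C_l$ and $D_l$ and any stopping node $\tau$,
  \begin{equation}\label{eq:replica}
    \E_0 \prod_{l=1}^q \prod_{j \in D_l} \hat g_j(\tau,C_l) \le K^{\ov}.
  \end{equation}
  Suppose the $D_l$ are independent, have size at most $k$, and satisfy
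  $\Pr[S \subseteq D_l] \le \rho^{|S|}$ for all $S$.  Then for $M \ge 1$,
  \begin{equation}\label{eq:overlap}
    \E M^{\ov} \le \exp(M\lambda q(q-1)/2).
  \end{equation}
\end{lemma}
\begin{proof}
  For~\eqref{eq:replica}, keep one factor for each player in
  $\bigcup_l D_l$, bound the other $\ov$ factors by $K$, and use
  Fact~\ref{fact:tilt}(a).  For~\eqref{eq:overlap}, let
  $W_l = D_1 \cup \dots \cup D_{l-1}$, so that
  $\ov = \sum_l |D_l \cap W_l|$.  Given the earlier sets,
  \[
    \E M^{|D_l \cap W_l|}
    = \sum_{S \subseteq W_l} (M-1)^{|S|}\Pr[S \subseteq D_l]
    \le (1+M\rho)^{(l-1)k} \le e^{M\lambda(l-1)}. \qedhere
  \]
\end{proof}

It now suffices to study one player at a time, against the spread
weights produced by the others.  For a player $i$ and a stopping node
$\tau$ that does not depend on $C$, define
\[
  \delta(i,\tau) = \E_C \E_0 \Big[ \one[i \in C]\; w_{-i}(\tau,C)\;
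     g_i(\tau,C)\; \one[g_i(\tau,C) > K] \Big],
\]
where $C$ is a uniformly random $k$-set.

\begin{lemma}\label{lem:loop}
  If $\lambda \le K^{-4}$ and $\delta(i,\tau) \le n^{-3}$ for all $i$
  and $\tau$, then the advantage is $O(1/K)$.
\end{lemma}
\begin{proof}
  Suppose some player in $C$ overflows.  Let $i$ be the first to do so,
  and let this happen at its $t$-th bit.  At that node $g_j \le \hat g_j$
  for all other $j \in C$.  So this event has probability at most
  $\delta(i,\tau)$ under $P_1$, where $\tau$ is the node just after the
  $t$-th bit of player $i$, or the leaf if there is no such bit.  Summing
  over $i$ and $t$, the probability of an overflow in $C$ is at most
  $1/n$.

  Let $\hat P$ draw $C$ uniformly and then draw a leaf $v$ with
  probability $P_0(v)w(v,C)$.  This is a probability distribution by
  Fact~\ref{fact:tilt}(a).  It dominates $P_1$ on pairs $(C,v)$ with no
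  overflow in $C$, so the two are within $1/n$ in total variation.  By
  Lemma~\ref{lem:spread} with $q=2$, the $\chi^2$ divergence of its leaf
  from the leaf under $P_0$ is
  \[
    \E_0 \big(\E_C\, w(v,C)\big)^2 - 1 \le e^{K\lambda}-1 \le 2K^{-3}.
    \qedhere
  \]
\end{proof}

\subsection{A spread posterior keeps the likelihood ratios bounded}

\begin{lemma}\label{lem:holder}
  In the directed model, for any player $i$ and stopping node $\tau$,
  \[
    \E_{C \ni i}\E_0\big[w_{-i}(\tau,C)\, g_i(\tau,C)^m\big]
    \le \sqrt2\, \exp(mK^2\lambda r),
  \]
  where $C$ is uniform among the $k$-sets containing $i$.
\end{lemma}
\begin{proof}
  For possible rows $y_1,\dots,y_m$ of player $i$, put
  \[
    F_v(y_1,\dots,y_m)
    = \E_{C \ni i}\Big[w_{-i}(v,C)\prod_{a=1}^m L_C(y_a)\Big].
  \]
  Let $q = 2mr$.  The set $A_i(v)^m$ has measure $\alpha_i(v)^m$, so
  \[
    \E_{C \ni i}\big[w_{-i}(v,C)\,g_i(v,C)^m\big]
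    = \E[F_v \mid A_i(v)^m] \le \alpha_i(v)^{-m/q}\,\|F_v\|_q .
  \]
  By Cauchy--Schwarz and Fact~\ref{fact:tilt}(b), the quantity in the
  lemma is at most
  \[
    \big(\E_0\,\alpha_i(\tau)^{-1/r}\big)^{1/2}
    \big(\E_0\|F_\tau\|_q^2\big)^{1/2}
    \le \sqrt2\,\big(\E_0\|F_\tau\|_q^q\big)^{1/q}.
  \]
  Expand the $q$-th power using independent copies $C_1,\dots,C_q$, and
  let $D_l = C_l\setminus\{i\}$.  These sets satisfy the hypothesis
  of~\eqref{eq:overlap}, since $(k-1)/(n-1) \le \rho$.  For a uniform
  row $y$ we have $\E_y \prod_l L_{C_l}(y) = 2^{\ov}$.  Hence
  Lemma~\ref{lem:spread} gives
  \[
    \E_0\|F_\tau\|_q^q \le \E (2^mK)^{\ov} \le \exp(K^2\lambda q^2/2).
  \]
  Taking the $q$-th root finishes the proof.
\end{proof}

\begin{theorem}\label{thm:directed}
  In the directed model, a protocol in which each player writes at most
  $r \le n/(k^2K^4)$ bits has advantage $O(1/K) = o(1)$.
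\end{theorem}
\begin{proof}
  We have $\lambda \le \lambda r \le K^{-4}$, so the bound in
  Lemma~\ref{lem:holder} is at most $4$.  Since
  $g\,\one[g>K] \le K^{1-m}g^m$, we get $\delta(i,\tau) \le 4n^{-6}$.
  Now apply Lemma~\ref{lem:loop}.
\end{proof}

\begin{corollary}
  For $k \le n^{1/2-\eps}$, detecting a directed planted clique in the
  broadcast congested clique takes $n^{1-o(1)}/k^2 \ge n^{2\eps-o(1)}$
  rounds, even with messages of $O(\log n)$ bits.
\end{corollary}

\section{Tight lower bound on rounds in the undirected model}

In the undirected model, $\hat g_j(v,C)$ depends only on the elements of
$C$ below $j$.  The following inequality is designed for weights of this
kind.  Its exponential factors cancel the first-order terms, which we
control separately afterwards.

\begin{lemma}\label{lem:hyper}
  Suppose $\gamma = 2K^2\rho \le 1$, and define $p$ by
  $1-1/p = \gamma/m$.  Let $z_1,\dots,z_d \in \{0,1\}$ be independent
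  with mean $\rho$, and let $G_j \in [0,K]$ be a function of
  $z_1,\dots,z_{j-1}$.  Then every $f:\{\pm1\}^d \to [0,\infty)$
  satisfies
  \[
    \E_z\Bigg[\prod_{j} G_j^{z_j}e^{-\rho(G_j-1)}\cdot
    \Big(\E_{x \sim U} f(x)\prod_j (1+z_jx_j)\,e^{-\rho G_jx_j}\Big)^m\Bigg]
    \le \|f\|_p^m ,
  \]
  where $G_j^0=1$.
\end{lemma}
\begin{proof}
  First let $d=1$ and $f \ne 0$.  Put $u = \rho G_1$ and write
  $f(x) = s(1+\beta x)e^{ux}$ with $s>0$ and $|\beta| \le 1$.  The inner
  expectation is $s(1+z_1\beta)$.  We have
  $(1+\beta)^m \le 1+m\beta+2^m\beta^2$ and $2^mu \le \gamma/2$.  So the
  left side is
  \[
    s^me^{\rho-u}\big(1-\rho+u(1+\beta)^m\big)
    \le s^m\exp(mu\beta+\gamma\beta^2/2).
  \]
  Let $\mu$ be the distribution on $\{\pm1\}$ with mean $\beta$.  By
  Jensen's inequality and then Pinsker's,
  \[
    \ln\|f\|_p \ge \E_\mu \ln f - \frac1p\KL{\mu}{U}
    = \ln s+u\beta+\frac{\gamma}{m}\KL{\mu}{U}
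    \ge \ln s+u\beta+\frac{\gamma\beta^2}{2m}.
  \]
  This proves the case $d=1$.

  For $d>1$, let $\kappa(z_1,x_1) = (1+z_1x_1)e^{-\rho G_1x_1} \ge 0$
  and $f_{z_1} = \E_{x_1}\kappa(z_1,x_1)f(x_1,\cdot)$.  Apply the
  induction hypothesis to $f_{z_1}$ with $z_1$ fixed.  This bounds the
  left side by
  $\E_{z_1}[G_1^{z_1}e^{-\rho(G_1-1)}\|f_{z_1}\|_p^m]$.  By Minkowski's
  inequality, $\|f_{z_1}\|_p \le \E_{x_1}\kappa(z_1,x_1)\varphi(x_1)$,
  where $\varphi(x_1) = \|f(x_1,\cdot)\|_p$.  The case $d=1$ applied to
  $\varphi$ now gives the bound $\|\varphi\|_p^m = \|f\|_p^m$.
\end{proof}

Fix a player $i$ and a stopping node $\tau$, and consider the following
experiment $H$.  The set $C$ contains $i$, and contains each other vertex
independently with probability $\rho$.  The row $x$ of player $i$ is
planted on $C$.  Finally, $\tau$ takes the value $v$ with probability
\begin{equation}\label{eq:H}
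  P_0(v)\cdot\frac{\one[x \in A_i(v)]}{\alpha_i(v)}\cdot w_{-i}(v,C).
\end{equation}
These probabilities sum to $1$ by Fact~\ref{fact:tilt}(a).  Given only
$C$, the probability of $v$ is $P_0(v)\,w_{-i}(v,C)\,g_i(v,C)$.  The
first-order terms are
\[
  S = \rho\sum_{j \ne i}\big(\hat g_j(v,C)-1\big), \qquad
  Y = \rho\sum_{j<i}\hat g_j(v,C)\,x(j).
\]

\begin{lemma}\label{lem:drift}
  If $\lambda \le K^{-4}$, then $H(S>1)$ and $H(Y>1)$ are both at most
  $e^{-K/4}$.
\end{lemma}
\begin{proof}
  Condition on $C$ and $x$, and take any numbers $a_j \in [-1,1]$ for
  $j \notin C$.  Let $s_j = K\rho\, a_j(\hat g_j-1)$.  Then
  $|s_j| \le K^2\rho \le 1/2$ and $\sum_j s_j^2 \le K^4\lambda \le 1$.
  Each $1+s_j$ is a tilt for a player who has no tilt in~\eqref{eq:H}.
  So $\prod_{j \notin C}(1+s_j)$ has conditional mean $1$ by
  Fact~\ref{fact:tilt}(a).  Since $1+s \ge e^{s-s^2}$ for $|s| \le 1/2$,
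  Markov's inequality gives
  \begin{equation}\label{eq:tail}
    H\Big(\rho\sum_{j \notin C}a_j(\hat g_j-1) > \tfrac13
      \;\Big|\; C,x\Big) \le e^{1-K/3}.
  \end{equation}
  By a Chernoff bound, $|C| \le K^2k$ except with probability $e^{-K}$.
  In that case the terms with $j \in C$ contribute at most
  $K^3\lambda \le 1/3$ to each of $S$ and $Y$.  The claim for $S$ follows
  from~\eqref{eq:tail} with $a_j=1$.

  For $Y$, take $a_j = x(j)$ for $j<i$ and $a_j=0$ for $j>i$.  What
  remains of $Y$ is $\rho\sum_{j<i,\,j \notin C}x(j)$.  By Hoeffding's
  inequality, this exceeds $1/3$ with probability at most
  $e^{-1/(18\lambda)}$.
\end{proof}

\begin{theorem}\label{thm:rounds}
  In the undirected model with $k \le \sqrt n/K^2$, a protocol in which
  each player writes at most $r \le n/(kK^4)$ bits has advantage
  $O(1/K) = o(1)$.
\end{theorem}
\begin{proof}
  We check the hypothesis of Lemma~\ref{lem:loop}.  Write
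  $g = g_i(v,C)$.  A binomial variable with parameters $n$ and $k/n$ has
  mode $k$, so it equals $k$ with probability at least $1/(n+1)$.  Hence
  \[
    \delta(i,\tau) \le (n+1)\,H(g>K).
  \]
  With $x$ uniform in $A_i(v)$, define two functions of $(v,C)$:
  \[
    g^\circ = \E_x\big[L_C(x)\,\one[Y \le 1]\big], \qquad
    g^* = \E_x\big[L_C(x)\,e^{-Y}\big].
  \]
  Then $g^\circ \le e g^*$.  Also $H(Y>1 \mid v,C) = 1-g^\circ/g$, so
  $H(g>2g^\circ) \le 2H(Y>1)$.

  If $K < g \le 2g^\circ$ and $S \le 1$, then
  $g \le K^{1-m}(2eg^*)^m e^{1-S}$.  Together with
  Lemma~\ref{lem:drift}, this shows that
  \begin{equation}\label{eq:split}
    H(g>K) \le 3e^{-K/4}
      + e\,(2e)^mK^{1-m}\,\E_0\E_C\big[w_{-i}\,e^{-S}(g^*)^m\big],
  \end{equation}
  where $C$ is distributed as in $H$.

  Fix $v$ and let $z$ be the indicator vector of $C$.  Average over
  $z_n,z_{n-1},\dots,z_{i+1}$ in this order.  None of them affects
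  $g^*$, and each contributes a factor
  $(1+\rho(\hat g_j-1))e^{-\rho(\hat g_j-1)} \le 1$.  To the coordinates
  $j<i$ we apply Lemma~\ref{lem:hyper}, with $G_j = \hat g_j(v,C)$ and
  $f = \one_{A_i(v)}/\alpha_i(v)$.  This gives
  \[
    \E_C\big[w_{-i}\,e^{-S}(g^*)^m\big] \le \|f\|_p^m
    = \alpha_i(v)^{-\gamma}.
  \]
  Since $\gamma r \le 2/K^2 \le 1$, Fact~\ref{fact:tilt}(b) bounds the
  expectation in~\eqref{eq:split} by $2$.  So
  $H(g>K) \le n^{-6+o(1)}$ and $\delta(i,\tau) \le n^{-3}$.
\end{proof}

Appendix~\ref{app:upper} recalls the upper bound of $O((n/k)\log n)$
rounds.

\section{Tight lower bound on total communication}\label{sec:total}

In the \emph{block model} there are $k$ blocks $V_1,\dots,V_k$ of $N$
vertices each.  Player $a$ holds the rows $x_i$ for $i \in V_a$, where
$x_i$ lists the edges from $i$ to $V_1 \cup \dots \cup V_{a-1}$.  Under
$P_0$ all rows are uniform.  Under $P_1$ we draw $c_a \in V_a$ uniformly
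and independently, and row $c_a$ has density
$L_c(x) = \prod_{b<a}(1+x(c_b))$.  Throughout this section we assume that
$k \le c_1N/\log N$ for a small constant $c_1>0$.

\subsection{One row against a flat posterior}

Call a distribution on a block \emph{flat} if no vertex has probability
more than $5/N$.  Given flat distributions $\nu_b$ on $V_b$ for $b<a$,
define
\[
  y_b(x) = \sum_{j \in V_b}\nu_b(j)\,x(j), \qquad
  R_a(x) = \prod_{b<a}(1+y_b(x)).
\]
Thus $R_a$ is the density of a row planted on a fresh sample from
$\nu = \prod_{b<a}\nu_b$.  Call $x$ \emph{regular} if
\[
  |y_b(x)| \le \frac{1}{2\sqrt k} \text{ for all } b<a,
  \qquad\text{and}\qquad \Big|\sum_{b<a}y_b(x)\Big| \le \frac14 .
\]
Since $|\ln(1+y)-y| \le y^2$ for $|y| \le 1/2$, a regular row has
$|\ln R_a(x)| \le 1/2$.

\begin{lemma}\label{lem:sdpi}
  Let $\mu$ be a distribution on regular rows, and let
  $f(c) = \E_{x\sim\mu}[L_c(x)/R_a(x)]$.  Then
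  \[
    \E_{c\sim\nu}\big(1-\sqrt{f(c)}\big)^2
    \le \frac{40\,\KL{\mu}{U}+20}{N}.
  \]
\end{lemma}
\begin{proof}
  Draw $x \sim \mu$, and then independently for each $b<a$ set $c_b=j$
  with probability $\nu_b(j)(1+x(j))/(1+y_b(x))$.  The law of $c$ is
  $f\nu$, so it is enough to bound $\KL{f\nu}{\nu}$.

  Consider one block $b$.  Suppose the entries of $x$ in this block have
  a law $\eta$ supported on $|y_b| \le 1/(2\sqrt k)$, and let
  $d = \KL{\eta}{U}$.  Put $\xi_j = \E_\eta[x(j)/(1+y_b)]$.  The density
  of $c_b$ with respect to $\nu_b$ is $\xi_j$ plus a constant.  So its
  $\chi^2$ divergence from $\nu_b$ is
  $\mathrm{Var}_{j\sim\nu_b}(\xi_j) \le (5/N)\sum_j \xi_j^2$.

  For a Euclidean unit vector $u$ we have
  $\E_U e^{t\langle u,x\rangle} \le e^{t^2/2}$.  The inequality
  $\E_\eta\phi \le d+\ln\E_Ue^{\phi}$ therefore gives
  $\E_\eta\langle u,x\rangle \le \sqrt{2d}$ and
  $\E_\eta|\langle u,x\rangle| \le \sqrt{2(d+1)}$.  Since
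  $|1/(1+y_b)-1| \le 1/\sqrt k$,
  \[
    \langle u,\xi\rangle \le \sqrt{2d}+\sqrt{2(d+1)/k}.
  \]
  Hence $\sum_j\xi_j^2 \le 8d+4/k$, and the divergence of $c_b$ from
  $\nu_b$ is at most $(40d+20/k)/N$.

  By the chain rule, $\KL{f\nu}{\nu}$ is the sum over $b$ of the expected
  divergence of $c_b$ given $c_1,\dots,c_{b-1}$.  Given the entries of
  $x$ in the blocks before $b$, the variable $c_b$ is independent of
  $c_1,\dots,c_{b-1}$.  So by convexity, conditioning on those entries
  instead can only increase the $b$-th term.  Apply the one-block bound
  to each conditional law.  By the chain rule for $\mu$, the expected
  values of $d$ add up to $\KL{\mu}{U}$.
\end{proof}

\subsection{The decoy distribution}

Given a protocol that writes at most $B$ bits, we add an opening phase.
For $a=1,\dots,k$ in turn, the flat distributions
$\nu_1,\dots,\nu_{a-1}$ are already known, and player $a$ says whether
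all its rows are regular.  If they are not, the protocol \emph{halts}.
Otherwise the player writes $\lfloor k\ln R_a(x_i)\rfloor$ for each
$i \in V_a$, and we set
\[
  \tilde R_i = \exp\big(\lfloor k\ln R_a(x_i)\rfloor/k\big), \qquad
  \nu_a(i) = \tilde R_i\Big/\sum_{j \in V_a}\tilde R_j .
\]
Then $\nu_a(i) \le e^{3/2}/N$, so $\nu_a$ is flat.  After this phase the
original protocol is run.  The whole transcript $\pi$ has
$B+O(kN\log N)$ bits.

For $T \subseteq [k]$, define an experiment $Q_{c,T}$ in which the input
of player $a$ is drawn when its turn in the opening phase comes.  Row
$c_a$ has density $L_c$ if $a \in T$ and density $R_a$ if $a \notin T$.
The other rows are uniform.  We also use $Q_{c,T}$ for the law of the
transcript.  Thus $\E_cQ_{c,[k]}$ is the law of the transcript under
$P_1$.  We call $Q = \E_cQ_{c,\emptyset}$ the \emph{decoy distribution}.

The $\nu_b$ can be read from $\pi$.  So, writing $\E_{A_a}$ for the
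average over $A_a(\pi)$,
\begin{equation}\label{eq:product}
  Q_{c,T}(\pi) = P_0(\pi)\prod_{a \in T}\E_{A_a}L_c(x_{c_a})
     \prod_{a \notin T}\E_{A_a}R_a(x_{c_a}).
\end{equation}
If $\pi$ halts, the players whose turn did not come contribute a factor
of $1$.

\begin{lemma}\label{lem:decoy}
  Under $P_0$ and under each $Q_{c,T}$, the protocol halts with
  probability at most $N^{-3}$.  Moreover, the transcripts satisfy
  $\chi^2(Q\,\|\,P_0) \lesssim k^2/N^2$.
\end{lemma}
\begin{proof}
  Given the earlier inputs, each row can be drawn by taking a uniform row
  and setting at most one entry per block to $1$.  Doing so moves each
  $y_b$ by at most $10/N \le 1/(4\sqrt k)$, and their sum by at most
  $10k/N \le 1/8$.  Since $\sum_j\nu_b(j)^2 \le 5/N$, Hoeffding's
  inequality shows that the row is irregular with probability at most
  $2k\,e^{-N/(640k)}$.  A union bound over the $kN$ rows proves the first
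  claim when $c_1$ is small.

  The likelihood ratio of the decoy inputs against $P_0$ is
  $\prod_a \bar R_a$, where $\bar R_a = \frac1N\sum_{i \in V_a}R_a(x_i)$
  and the product is over the players whose turn comes.  Under $P_0$,
  given the earlier inputs, the $R_a(x_i)$ are independent with mean $1$
  and second moment at most $(1+5/N)^k \le 1+10k/N$.  Therefore
  $\E_0\prod_a\bar R_a^2 \le (1+10k/N^2)^k = 1+O(k^2/N^2)$.  Passing from
  the inputs to the transcript cannot increase $\chi^2$.
\end{proof}

\begin{lemma}\label{lem:single}
  $\displaystyle \sum_{a=1}^k \E_c\, h^2(Q_{c,\emptyset},Q_{c,\{a\}})
   \lesssim \frac{B+kN\log N}{N^2}.$
\end{lemma}
\begin{proof}
  Transcripts that halt contribute at most $2kN^{-3}$.
  By~\eqref{eq:product}, any other transcript $\pi$ contributes
  \begin{equation}\label{eq:contribution}
    Q(\pi)\sum_a\E_{c \sim Q(\cdot\mid\pi)}\big(1-\sqrt{f_a(c)}\big)^2,
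    \qquad
    f_a(c) = \frac{\E_{A_a}L_c(x_{c_a})}{\E_{A_a}R_a(x_{c_a})}.
  \end{equation}
  The decoy posterior $Q(c\mid\pi)$ is proportional to
  $\prod_b\E_{A_b}R_b(x_{c_b})$.  On $A_b$ we have
  $\tilde R_i \le R_b(x_i) \le e^{1/k}\tilde R_i$ for all $i \in V_b$.
  So whatever the original protocol has written,
  \[
    Q(c\mid\pi) \le e\prod_{b=1}^k\nu_b(c_b).
  \]

  Fix $a$ and $c_a=i$.  Let $\mu_i^0$ be the law of row $i$ when the
  input is uniform in $A_a$, and let $\mu_i$ be proportional to
  $R_a\mu_i^0$.  Then $\mu_i$ is supported on regular rows, and
  $f_a(c) = \E_{\mu_i}[L_c/R_a]$.  Since
  $\mu_i \le e^{1/k}\mu_i^0 \le 2\mu_i^0$ and $t\ln t \ge -1/e$,
  \[
    \KL{\mu_i}{U} \le \ln 2 + 2\,\E_{\mu_i^0}\max\{0,\ln(\mu_i^0/U)\}
    \le 2\,\KL{\mu_i^0}{U}+2 .
  \]
  Subadditivity of entropy gives
  $\sum_{i \in V_a}\KL{\mu_i^0}{U} \le \ln(1/\alpha_a(\pi))$.  Apply
  Lemma~\ref{lem:sdpi} and average over $i$ under the flat distribution
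  $\nu_a$.  The sum over $a$ in~\eqref{eq:contribution} is then at most a
  constant times
  \[
    \sum_a\Big(\frac{\ln(1/\alpha_a(\pi))}{N^2}+\frac1N\Big)
    = \frac{\ln(1/P_0(\pi))}{N^2}+\frac kN .
  \]
  Finally, $\E_Q\ln(1/P_0(\pi))$ is the entropy of $Q$ plus
  $\KL{Q}{P_0}$.  The first is $O(B+kN\log N)$, and the second is $O(1)$
  by Lemma~\ref{lem:decoy}.
\end{proof}

\subsection{Communication, streaming and linear measurements}

\begin{theorem}\label{thm:total}
  In the block model with $k \le c_1N/\log N$, a protocol that writes at
  most $B$ bits has advantage $O(\sqrt{B+kN\log N}/N)$.  In particular,
  if $c_1$ is small enough, advantage $1/3$ requires $B = \Omega(N^2)$.
\end{theorem}
\begin{proof}
  By~\eqref{eq:product}, Jayram's inequality (Lemma~\ref{lem:jayram})
  applies to the family $Q_{c,T}$ for each $c$.  With
  Lemma~\ref{lem:single}, it gives
  \[
    \E_c\,h^2(Q_{c,\emptyset},Q_{c,[k]}) \lesssim (B+kN\log N)/N^2 .
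  \]
  So $Q$ is within $O(\sqrt{B+kN\log N}/N)$ in total variation of the
  transcript under $P_1$.  By Lemma~\ref{lem:decoy}, it is within
  $O(k/N)$ of the transcript under $P_0$.  The transcript determines the
  original output unless it halts, which has probability at most
  $N^{-3}$.
\end{proof}

We now return to the standard undirected problem.  In a vertex arrival
stream, each vertex comes with its edges to the earlier vertices.  The
algorithm must be correct with probability $2/3$ under each of $P_0$ and
$P_1$, with the order chosen by an adversary who sees the graph.  Any
algorithm for arbitrary edge streams is also an algorithm of this kind.

\begin{corollary}\label{cor:stream}
  There is a constant $c_0>0$ such that the following holds for
  $k \le c_0\sqrt{n/\log n}$.  A $p$-pass vertex arrival algorithm for
  planted clique needs $\Omega(n^2/(pk^3))$ bits of memory.  An algorithm
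  that takes adaptive linear measurements of the adjacency matrix, with
  integer coefficients bounded by $n^{O(1)}$, needs
  $\Omega(n^2/(k^3\log n))$ measurements.
\end{corollary}
\begin{proof}
  Take an instance of the block model with $N = \lfloor n/k\rfloor$.
  Using public coins, add $n-kN$ further vertices with random edges, fill
  in the edges inside the blocks at random, and relabel all vertices by a
  random permutation.  The resulting graph has exactly the standard null
  or planted distribution.

  The players stream the blocks in order, followed by the extra vertices.
  Under either distribution, an adversary who sees the graph can sample
  this order from its conditional law.  An algorithm with $s$ bits of
  memory thus gives a protocol with $O(pks)$ bits.  A linear measurement
  is a sum of a public term and one term per player, so it costs
  $O(k\log n)$ bits.  Both claims follow from Theorem~\ref{thm:total}.
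\end{proof}

\appendix

\section{Upper Bounds by Subsampling}\label{app:upper}

The following protocols are standard; see~\cite{CG19}.  Let
$k \ge 10\log n$, and let $W$ consist of the first
$\lceil 10(n/k)\log n\rceil$ vertices.  Each vertex of $W$ writes its
edges inside $W$, which takes $O((n/k)\log n)$ rounds.  The players accept
if $W$ contains a clique of size at least $3\log n$.  Under $P_1$ this
happens with probability $1-o(1)$ by a Chernoff bound.  Under $P_0$ it
happens with probability $o(1)$ by a union bound.

In the block model, let $W$ contain $\lceil 10(N/k)\log n\rceil$ vertices
from each block.  For $k \le N$, the same test uses $O(N^2\log^2 n)$ bits
in total.

\section{Hellinger Distance for Product Transcripts}

We include the argument of~\cite{Jay09}, because the inputs in
$Q_{c,T}$ are drawn adaptively and we need the inequality to follow from
the product form alone.

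\begin{lemma}[\cite{Jay09}]\label{lem:jayram}
  Suppose the distributions $Q_T$, for $T \subseteq [k]$, satisfy
  $Q_S(\pi)Q_T(\pi) = Q_\emptyset(\pi)Q_{S\cup T}(\pi)$ for all $\pi$ and
  all disjoint $S,T$.  Then
  \[
    h^2(Q_\emptyset,Q_{[k]}) \le 4\sum_{a=1}^k h^2(Q_\emptyset,Q_{\{a\}}).
  \]
\end{lemma}
\begin{proof}
  Let $d(T) = h^2(Q_\emptyset,Q_T)$.  The hypothesis gives
  $d(S\cup T) = h^2(Q_S,Q_T)$ for disjoint $S$ and $T$.  Since $h$ is a
  Euclidean distance, any disjoint sets $T_1,\dots,T_t$ satisfy
  \[
    \sum_{i<j}d(T_i\cup T_j) = \sum_{i<j}h^2(Q_{T_i},Q_{T_j})
    \le t\sum_i d(T_i).
  \]
  For even $t$, a random perfect matching contains each pair with
  probability $1/(t-1)$.  So we can merge the sets in pairs while
  multiplying the sum of $d$ by at most $t/(t-1)$.  Start from the
  singletons, padded with empty sets to a power of two, and merge until
  one set remains.  The total loss is at most
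  $\prod_{l\ge1}(1-2^{-l})^{-1} < 4$.
\end{proof}

\end{document}
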